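\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\br}{\bar\rho}
\newcommand{\be}{\bar e}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Mean}{Mean}

\begin{document}

\title[Long-Time Asymptotics of Defocusing gKdV]{Long-Time Asymptotics of Mass and Energy for Large Solutions of the Defocusing Generalized KdV Equation}
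\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing generalized Korteweg--de Vries equation with a mass-subcritical power $2\le p<5$, for real, complex or vector-valued solutions. For every solution of finite energy, the distributions of mass and energy in the variable $x/t$ converge as $t\to\infty$, and both limits are given by a single measure. Along a set of times of density one, the solution oscillates at the wave number $\sqrt{-x/(3t)}$ and its Fourier spectrum converges to the same measure. These consequences of the Deift--Zhou formula therefore hold without integrability, smallness or weights. We do not determine the phase or prove scattering. Near the origin we obtain a decay estimate whose constant is independent of the data. For the modified KdV equation with data on a half-line we find its sharp form, which is given by the Hastings--McLeod solution of Painlev\'e II.
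\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behavior of large solutions to the defocusing generalized KdV equation (gKdV)
\begin{equation}\label{gkdv}
u_t+u_{xxx}=\big(|u|^{p-1}u\big)_x,\qquad (x,t)\in\R\times\R^+,\qquad 2\le p<5,
\end{equation}
where $u$ takes values in $\R^n$. For $n=1$ and $p=3$, the function $w=u/\sqrt2$ solves the modified KdV equation (MKdV)
\begin{equation}\label{mkdv}
w_t+w_{xxx}-6w^2w_x=0 .
\end{equation}
For $n=2$ and $p=3$ one obtains the non-integrable complex MKdV equation of Karney--Sen--Chu \cite{KSC}. For the Cauchy problem we refer to Kato \cite{Kato} and Kenig--Ponce--Vega \cite{KPV}. Harrop-Griffiths--Killip--Vi\c{s}an \cite{HGKV} proved that \eqref{mkdv} is globally well-posed in $H^s$ for every $s>-\frac12$.

The long-time behavior of \eqref{mkdv} is known through inverse scattering. Let $r$ be the reflection coefficient, and put $z_0=\sqrt{-x/(12t)}$ and $\kappa=-\frac1{2\pi}\log(1-|r(z_0)|^2)$. When $-x/t$ stays in a compact subset of $(0,\infty)$,
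\begin{equation}\label{DZ}
w(x,t)=\Big(\frac{\kappa}{3tz_0}\Big)^{1/2}\cos\big(16tz_0^3-\kappa\log(192tz_0^3)+\varphi(z_0)\big)+o(t^{-1/2}).
\end{equation}
For $|x|\lesssim t^{1/3}$ the solution is described by a Painlev\'e II transcendent. Deift--Zhou \cite{DZ} proved this for Schwartz data, and Chen--Liu \cite{CL} for data in weighted $L^2$ spaces. Formula \eqref{DZ} says in particular that the mass acquires a limiting distribution over the rays $x=-vt$, and that the wave number on each ray is the one with group velocity $-v$.

Chen and Liu ask how far one can go without complete integrability, and observe that the available PDE methods need small data. For small localized solutions see Hayashi--Naumkin \cite{HN1,HN2}, Germain--Pusateri--Rousset \cite{GPR} and Harrop-Griffiths \cite{HG}. Large real solutions of the defocusing equation are known to scatter for $p=5$, by Dodson \cite{Dod}, and for odd integers $p>5$, by Farah--Linares--Pastor--Visciglia \cite{FLPV}.

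Much less is known for large data in the range $p<5$, which contains the MKdV power. Masaki--Segata \cite{MS} give conditional scattering criteria. Tao \cite{Tao} discovered that the center of energy moves to the left faster than the center of mass. This excludes strongly localized soliton-like solutions; see also Kwon--Shao \cite{KS} and Steinerberger \cite{St}. These dispersion results do not produce a limit as $t\to\infty$.

In the present paper we construct such a limit for every finite energy solution of \eqref{gkdv}. The result covers the short-range powers $3<p<5$ and the long-range powers $2\le p\le3$ alike.

\subsection{Local conservation laws}

Write $f(u)=|u|^{p-1}u$. The densities of mass and energy and their currents are
\begin{align*}
\rho&=|u|^2, & j&=3|u_x|^2+\tfrac{2p}{p+1}|u|^{p+1},\\
e&=\tfrac12|u_x|^2+\tfrac1{p+1}|u|^{p+1}, & k&=\tfrac32|u_{xx}|^2+2u_x\cdot f(u)_x+\tfrac12|f(u)|^2 .
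\end{align*}
All four are nonnegative, since $f$ is the gradient of a convex function. They satisfy
\begin{equation}\label{laws}
\rho_t+\rho_{xxx}=j_x,\qquad e_t+e_{xxx}=k_x,\qquad j=6e+\tfrac{2p-6}{p+1}|u|^{p+1}.
\end{equation}

\begin{definition}\label{def:sol}
A \emph{finite energy solution} is a distributional solution
$$u\in L^\infty(\R^+;H^1(\R))\cap C([0,\infty);H^1_{\rm loc}(\R))$$
of \eqref{gkdv} with Kato's smoothing property: for each $T$, the quantity $\int_0^T\int_a^{a+1}|u_{xx}|^2\,dx\,dt$ is bounded in $a\in\R$ and tends to $0$ as $a\to+\infty$.
\end{definition}

Such a solution exists for every $u_0\in H^1$, by the standard vanishing viscosity method and the smoothing estimate of \cite{Kato}. Our results hold for all of them, so uniqueness plays no role.

The regularity in Definition \ref{def:sol} is enough to derive \eqref{laws} by mollifying in $x$, because $u_{xx}$ and $f(u)_x$ are locally square integrable. The first law gives conservation of mass, and hence $u\in C([0,\infty);L^2)$. We put
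$$m_0=\|u_0\|_{L^2}^2,\qquad E_*=\sup_{t\ge0}\int e\,dx .$$

Call a weight $\omega(x,t)$ \emph{admissible} if, locally uniformly in $t$, the functions $\omega$ and $\omega_t$ are bounded, $\omega\to0$ as $x\to-\infty$, and the first three $x$-derivatives of $\omega$ decay exponentially in $|x|$. For such weights
\begin{equation}\label{weighted}
\frac{d}{dt}\int\omega\rho=\int(\omega_t+\omega_{xxx})\rho-\int\omega_xj,\qquad
\frac{d}{dt}\int\omega e=\int(\omega_t+\omega_{xxx})e-\int\omega_xk,
\end{equation}
in the sense of absolutely continuous functions. To see this, cut off $\omega$ at $|x|\sim L$ and let $L\to\infty$. The extra term containing $k$ vanishes on the right by the smoothing property. It vanishes on the left because the smoothing quantity is bounded and $\omega\to0$.

\subsection{Main results}

We distinguish three regions:
\begin{itemize}
\item Region I: $x\sim-t$, the oscillatory region;
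\item Region II: $t^{1/3}\ll-x\ll t$, the transition region;
\item Region III: $x\ge-Ct^{1/3}$, the self-similar region and everything to its right.
\end{itemize}
Our main theorem describes the solution on the scale of Region I.

\begin{theorem}\label{thm:main}
Let $2\le p<5$ and let $u$ be a finite energy solution of \eqref{gkdv}. There is a positive measure $\mu$ on $[0,\infty)$, with total mass $m_0$ and $\int v\,d\mu\le6E_*$, such that the following hold.
\begin{enumerate}
\item[(i)] For every bounded continuous $\phi$,
$$\lim_{t\to\infty}\int\phi\Big(-\frac xt\Big)|u(x,t)|^2\,dx=\int\phi(v)\,d\mu(v).$$
\item[(ii)] For every continuous compactly supported $\phi$,
$$\lim_{t\to\infty}\int\phi\Big(-\frac xt\Big)e(x,t)\,dx=\frac16\int v\,\phi(v)\,d\mu(v).$$
\end{enumerate}
Moreover, there is a set $\cT\subset\R^+$ of density one such that the following hold as $t\to\infty$ in $\cT$.
\begin{enumerate}
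\item[(iii)] For every $\Lambda>0$,
$$\int_{|x|\le\Lambda t}\Big|3u_{xx}-\frac xt\,u\Big|^2dx\longrightarrow0 .$$
\item[(iv)] For every bounded continuous $\phi$,
$$\Big\|\phi\Big(-\frac xt\Big)u(t)-\phi(-3\partial_x^2)u(t)\Big\|_{L^2}\longrightarrow0,\qquad
\int\phi(3\xi^2)|\hat u(\xi,t)|^2\,d\xi\longrightarrow\int\phi\,d\mu .$$
\end{enumerate}
\end{theorem}

\begin{remark}
If $u$ scatters in $L^2$ to $e^{-t\partial_x^3}u_+$, then $\mu$ is the image of $|\hat u_+|^2d\xi$ under $\xi\mapsto3\xi^2$. For the MKdV equation with weighted data, \eqref{DZ} shows that $\mu$ is the image of $-\frac4\pi\log(1-|r(z)|^2)\,dz$, $z>0$, under $z\mapsto12z^2$. So $\mu$ takes the place of $|r|$ when there is no Lax pair. By (iv), each of the infinitely many quantities $\int\phi(3\xi^2)|\hat u|^2d\xi$ has a limit along $\cT$.
\end{remark}

\begin{remark}\label{rmk:limits}
Theorem \ref{thm:main} is weaker than a pointwise formula such as \eqref{DZ}, and it does not settle large data scattering. We do not prove that $\mu$ is absolutely continuous, and in particular we do not exclude an atom at $v=0$, of any size. Nor do we exclude that energy escapes at infinite speed, so that $\int v\,d\mu<6E_*$.

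Related equations show that the phase and the regularity of $\mu$ are real issues. Modified scattering to a fixed profile can fail for the defocusing cubic Schr\"odinger equation with $L^2$ data \cite{Chen}. The focusing mass-critical gKdV equation has a decaying solution whose spectrum converges to an atom \cite{XYZ}.
\end{remark}

In Regions II and III we have a bound that does not see the size of the data on the left.

\begin{theorem}\label{thm:universal}
Let $2\le p<5$. There is a constant $C_p$ such that every finite energy solution satisfies
$$\int_{-L}^\infty|u(x,t)|^2\,dx\le\int_L^\infty|u_0|^2\,dx+C_p\,L\Big(\frac Lt\Big)^{\frac2{p-1}},\qquad t>0,\quad L\ge t^{1/3}.$$
\end{theorem}

Thus no mass remains in $x\ge-o(t^{2/(p+1)})$. If $p=3$ and $\int_0^\infty x|u_0|^2dx<\infty$, the mass in Region III is $O(t^{-1/3})$ for every $n$. This is the order given by the Painlev\'e asymptotics of \cite{DZ,CL}.

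For the MKdV equation the optimal bound can be computed. For $0\le\alpha\le1$ let $q_\alpha$ be the solution of
$$q''=sq+2q^3,\qquad q(s)/\Ai(s)\to\alpha\quad\text{as }s\to+\infty .$$
These are the Ablowitz--Segur solutions \cite{AS} for $\alpha<1$ and the Hastings--McLeod solution \cite{HM} for $\alpha=1$.

\begin{theorem}\label{thm:HM}
Let $w_0\in L^2(\R)$ be real and vanish for $x>0$, and let $w$ be the solution of \eqref{mkdv} given by \cite{HGKV}. Suppose $\tanh\|w_0\|_{L^1}\le\alpha\le1$, where $\tanh\infty=1$. Then for all $x\in\R$ and $t>0$,
\begin{equation}\label{HMbound}
\int_x^\infty w(y,t)^2\,dy\le\frac1{(3t)^{1/3}}\int_{x/(3t)^{1/3}}^\infty q_\alpha(s)^2\,ds .
\end{equation}
For each $x$, $t$ and $\alpha$, the right side is the supremum of the left side over all such data.
\end{theorem}

\subsection{Notations}

The Fourier transform is unitary on $L^2$. In Sections \ref{sec:avg}--\ref{sec:asy}, the constants $c,C>0$ depend on $p$, $m_0$, $E_*$ and any test function that has been fixed. For a density $g(x,t)$ we write
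$$g[\phi](t)=\int\phi(-x/t)\,g(x,t)\,dx,\qquad \mu(\phi)=\int\phi\,d\mu .$$
The argument of $\phi$ is always called $v$. We write $\Mean h=\lim_{T\to\infty}\frac1T\int_2^Th(t)\,dt$ when this limit exists. A set has density one if its indicator function has mean one. We assume throughout that $m_0>0$.

\subsection{Some discussion}

Theorem \ref{thm:main} is a nonlinear version of the existence of the asymptotic velocity in quantum scattering theory \cite{DG}. For the defocusing Schr\"odinger equation with weighted data, convergence of the rescaled mass density was proved by Carles--Carrapatoso--Hillairet \cite{CCH}. That equation has a pseudoconformal identity, which rests on three conservation laws. For \eqref{gkdv} no such identity is known, and we use only the two laws in \eqref{laws}.

The first step (Section \ref{sec:avg}) is to average the densities over the length $t^{1/3}$. The averages behave like a gas with density $\rho$ and momentum close to $-6e$. Its pressure is nonnegative up to an error that is integrable in time, and the integrability is where $p<5$ enters. The algebra behind the positivity is Tao's \cite{Tao}. Localized interaction versions of it appear in \cite{Dod,FLPV}, where they are used to exclude compact solutions.

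The second step (Section \ref{sec:mass}) is to pass to the mass coordinate of this gas. Integrability of the pressure implies that the energy, as a function of the mass coordinate, has a limit.

The third step (Section \ref{sec:asy}) uses the conservation laws one after the other. The energy determines the speed of each mass level, which gives (i). The mass law then gives (ii). The energy law gives the limit of the current $k$, and a square expanded in terms of $\rho$, $e$ and $k$ gives (iii) and (iv).

Theorem \ref{thm:universal} (Section \ref{sec:univ}) combines Kato's identity with an absorption argument familiar from semilinear elliptic equations \cite{Br}. Theorem \ref{thm:HM} (Section \ref{sec:HM}) follows from an inequality between Hankel operators. Hankel operators were used for the KdV equation with very general data on the left half-line by Grudsky--Rybkin \cite{GR}.

\section{Averaging}\label{sec:avg}

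Let $\eta(s)=\pi^{-1}\sech s$, so that $\int\eta=1$ and $|\eta''|\le\eta$. Put $\eta_R=R^{-1}\eta(\cdot/R)$, and write $\bar g$ or $\av g$ for $\eta_R*g$. Then
\begin{equation}\label{second}
|\bar g_{xx}|\le R^{-2}\,\bar g\qquad\text{whenever }g\ge0 .
\end{equation}
Set $a=\av{|u_x|^2}$ and $P=\av{|u|^{p+1}}$, so that $\be=\frac a2+\frac P{p+1}$. Note that $\br>0$ everywhere, and that $P\ge\br^{(p+1)/2}$ by Jensen's inequality.

\begin{lemma}\label{lem:tao}
For almost every $t$ and all $x\in\R$, $R>0$,
$$\br\,\bar k-\be\,\bar j\ge c\,\be P-CR^{-2}\br\,\be .$$
\end{lemma}

\begin{proof}
Fix $x$, so that $\av\cdot$ is the mean with respect to a probability measure. Define the numbers
$$\ell=\frac a{\br},\qquad \lambda=-\frac{\av{u\cdot u_{xx}}}{\br}=\ell-\frac{\br_{xx}}{2\br},\qquad D=\av{u_x\cdot f(u)_x}\ge0 .$$
By \eqref{second}, $|\lambda-\ell|\le\frac12R^{-2}$. The functions
$$g_1=u_{xx}+\lambda u,\qquad g_2=f(u)-\frac P{\br}\,u$$
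are orthogonal to $u$ with respect to $\av\cdot$. Hence
\begin{align*}
\av{|u_{xx}|^2}&=\lambda^2\br+\av{|g_1|^2}\ge\ell^2\br-R^{-2}a+\av{|g_1|^2},\\
\av{|f(u)|^2}&=P^2/\br+\av{|g_2|^2},\\
\av{f(u)\cdot u_{xx}}&=-\lambda P+\av{g_1\cdot g_2}.
\end{align*}
Since $P_{xx}/(p+1)=D+\av{f(u)\cdot u_{xx}}$, the last line and \eqref{second} give
$$D\ge\ell P-\av{g_1\cdot g_2}-R^{-2}P .$$
Now use $2D\ge\sqrt3D$ and $\frac32|g_1|^2-\sqrt3\,g_1\cdot g_2+\frac12|g_2|^2\ge0$ in the definition of $\bar k$. We obtain
$$\br\,\bar k\ge\tfrac32a^2+\sqrt3\,aP+\tfrac12P^2-CR^{-2}\br\,\be .$$
On the other hand,
$$\be\,\bar j=\tfrac32a^2+\frac{p+3}{p+1}\,aP+\frac{2p}{(p+1)^2}\,P^2 .$$
For $p\ge2$ we have $\frac{p+3}{p+1}\le\frac53<\sqrt3$ and $\frac{2p}{(p+1)^2}\le\frac49<\frac12$. The lemma follows.
\end{proof}

From now on $t\ge2$ and
$$R=t^{1/3},\qquad\text{so that}\qquad \dot R=\tfrac13R^{-2}.$$
Let $\tilde\eta(s)=s\eta(s)$. Since $\partial_t\eta_R=-\dot R\,\partial_x\tilde\eta_R$, the identities \eqref{weighted} give
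\begin{equation}\label{avlaws}
\br_t=\cJ_x,\qquad \be_t=\cK_x,
\end{equation}
where
\begin{equation}\label{JK}
\cJ=\bar j-\br_{xx}-\dot R\,\tilde\eta_R*\rho,\qquad \cK=\bar k-\be_{xx}-\dot R\,\tilde\eta_R*e .
\end{equation}
The quantity that plays the role of density times pressure is
$$\cG=\br\,\cK-\be\,\cJ .$$

\begin{proposition}\label{prop:G}
There is $\delta>0$ such that
$$\cG\ge c\,\be P-Ct^{-1-\delta}(\br+\be).$$
\end{proposition}

\begin{proof}
Considering $|s|\le2\log t$ and $|s|>2\log t$ separately, we have $|\tilde\eta(s)|\le2(\log t)\,\eta(s)+Ct^{-1}$. Thus for $g=\rho$ or $g=e$,
$$|\dot R\,\tilde\eta_R*g|\le Ct^{-2/3}(\log t)\,\bar g+Ct^{-2}.$$
With \eqref{second} and Lemma \ref{lem:tao}, this gives
$$\cG\ge c\,\be P-Ct^{-2/3}(\log t)\,\br\,\be-Ct^{-2}(\br+\be).$$
By Young's inequality and $\br^{(p+1)/2}\le P$,
$$Ct^{-2/3}(\log t)\,\br\le\frac c2P+C'\big(t^{-2/3}\log t\big)^{\frac{p+1}{p-1}} .$$
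Finally $\frac23\cdot\frac{p+1}{p-1}=1+\frac{5-p}{3(p-1)}$. Any $0<\delta<\frac{5-p}{3(p-1)}$ will do.
\end{proof}

\section{The mass coordinate}\label{sec:mass}

Define
$$M(x,t)=\int_x^\infty\br(y,t)\,dy .$$
By \eqref{weighted}, $M$ is $C^1$, with $M_x=-\br<0$ and $M_t=-\cJ$. For each $t$ it is a decreasing bijection of $\R$ onto $(0,m_0)$. Its inverse $X(m,t)$ satisfies
\begin{equation}\label{Xdot}
X_t=-\frac{\cJ}{\br}(X,t).
\end{equation}
For $\gamma\in C^1([0,m_0])$ with $\gamma(m_0)=0$, set
$$I_\gamma(t)=\int\gamma(M(x,t))\,\be(x,t)\,dx .$$

\begin{proposition}\label{prop:I}
The functions $\cG$ and $\be P$ are integrable on $\R\times[2,\infty)$. For every $\gamma$ as above, the limit $I_\gamma(\infty)=\lim_{t\to\infty}I_\gamma(t)$ exists.
\end{proposition}

\begin{proof}
By \eqref{avlaws},
\begin{equation}\label{div}
\partial_t\big(\gamma(M)\be\big)=\partial_x\big(\gamma(M)\cK\big)+\gamma'(M)\,\cG .
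\end{equation}
Integrate this over $[-L,L]\times[t_1,t_2]$ and let $L\to\infty$. By Definition \ref{def:sol}, $\int_{t_1}^{t_2}|\cK(x,t)|\,dt$ is bounded in $x$ and tends to $0$ as $x\to+\infty$. Also $\gamma(M)\to0$ as $x\to-\infty$, uniformly on $[t_1,t_2]$. So the boundary terms at $x=\pm L$ disappear.

First take $\gamma(m)=m_0-m$. The negative part of $\cG$ is integrable on $\R\times[2,\infty)$ by Proposition \ref{prop:G}. Monotone convergence therefore gives
$$\int_2^T\!\!\int\cG\,dx\,dt=I_\gamma(2)-I_\gamma(T)\le m_0E_* .$$
Hence $\cG$ is integrable, and so is $\be P$, by Proposition \ref{prop:G} again. For general $\gamma$, \eqref{div} now gives
$$|I_\gamma(t_2)-I_\gamma(t_1)|\le\|\gamma'\|_\infty\int_{t_1}^{t_2}\!\!\int|\cG|\,dx\,dt,$$
which tends to $0$ as $t_1,t_2\to\infty$.
\end{proof}

\begin{corollary}\label{cor:V}
The function $V(t)=\int|u|^{p+1}dx$ has $\Mean V=0$.
\end{corollary}

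\begin{proof}
Let $A=\|u(t)\|_{L^\infty}=|u(x_0,t)|$. The $H^1$ bound implies $|u|\ge A/2$ on an interval of length $cA^2\le1$ centered at $x_0$. Hence $P\ge cR^{-1}A^{p+3}$ for $|x-x_0|\le R$. Since $\be\ge P/(p+1)$, Proposition \ref{prop:I} yields
$$\int_2^\infty t^{-1/3}\|u(t)\|_{L^\infty}^{2p+6}\,dt<\infty .$$
So $\|u\|_{L^\infty}^{2p+6}$ has mean zero. We conclude by $V\le m_0\|u\|_{L^\infty}^{p-1}$ and H\"older's inequality.
\end{proof}

\begin{proposition}\label{prop:X}
There is a nondecreasing function $h:(0,m_0)\to[0,\infty)$ such that
$$\lim_{t\to\infty}\frac{X(m,t)}t=-h(m)\qquad\text{for almost every }m .$$
\end{proposition}

\begin{proof}
Let $\gamma\in C^1_c((0,m_0))$. By \eqref{Xdot} and the substitution $m=M(x,t)$,
$$\frac d{dt}\int\gamma(m)X(m,t)\,dm=-\int\gamma(M)\,\cJ\,dx .$$
From \eqref{laws} and \eqref{JK} we have $\|\cJ-6\be\|_{L^1_x}\le C(V+t^{-2/3})$. We integrate in time and use Proposition \ref{prop:I} and Corollary \ref{cor:V}. With $h_t=-X(\cdot,t)/t$, the result is
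\begin{equation}\label{weakX}
\lim_{t\to\infty}\int\gamma\,h_t\,dm=6I_\gamma(\infty).
\end{equation}

Each $h_t$ is nondecreasing. If $\gamma_-,\gamma_+\ge0$ have integral one and are supported to the left and to the right of $m$, then $\int\gamma_-h_t\le h_t(m)\le\int\gamma_+h_t$. So the $h_t$ are locally uniformly bounded. By Helly's theorem, every sequence $t_i\to\infty$ has a subsequence along which $h_t$ converges pointwise to a nondecreasing function.

By \eqref{weakX}, all these limits agree almost everywhere. Being monotone, they agree at each point of continuity of any one of them, which we call $h$. This proves the convergence. Finally $h\ge0$, because $I_\gamma\ge0$ when $\gamma\ge0$.
\end{proof}

\section{Long-Time Asymptotics}\label{sec:asy}

We now prove Theorem \ref{thm:main}. Let $\mu$ be the image under $h$ of Lebesgue measure on $(0,m_0)$.

\subsection{The mass}

If $\phi$ is bounded and Lipschitz, then $|\rho[\phi]-\br[\phi]|\le CR/t$. By Proposition \ref{prop:X} and dominated convergence,
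$$\br[\phi](t)=\int_0^{m_0}\phi\big(h_t(m)\big)\,dm\longrightarrow\mu(\phi).$$
For finite positive measures, convergence against bounded Lipschitz functions implies convergence against bounded continuous ones. This proves (i).

\subsection{The energy}

We first check that no energy stays far to the right.

\begin{lemma}\label{lem:right}
We have $\int_t^\infty e(x,t)\,dx\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\chi=1+\tanh$, so that $\chi'''\le4\chi'$. For fixed $t$, the weight
$$\omega(x,s)=\chi\Big(\frac{x-s/2-t/4}3\Big)$$
satisfies $\omega_x\ge0$ and $\omega_s+\omega_{xxx}\le(\frac4{27}-\frac16)\chi'\le0$. By \eqref{weighted},
$$\int_t^\infty e(x,t)\,dx\le\int\chi\Big(\frac{x-t/4}3\Big)e(x,0)\,dx\longrightarrow0 .\qedhere$$
\end{proof}

Let $\phi\in C_c^\infty(\R)$ and $\Phi(v)=\int_v^\infty\phi$. The weight $t\,\Phi(-x/t)$ is admissible, and \eqref{weighted} becomes
\begin{align}
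\frac d{dt}\big(t\,\rho[\Phi]\big)&=\rho[\Phi+v\phi]-j[\phi]+O(t^{-2}),\label{ray1}\\
\frac d{dt}\big(t\,e[\Phi]\big)&=e[\Phi+v\phi]-k[\phi]+O(t^{-2}).\label{ray2}
\end{align}
Taking the mean of \eqref{ray1} and using (i), we find $\Mean j[\phi]=\mu(v\phi)$. By \eqref{laws} and Corollary \ref{cor:V},
\begin{equation}\label{meane}
\Mean e[\phi]=\tfrac16\mu(v\phi).
\end{equation}
The function $\Phi$ is the sum of a function in $C_c^\infty$ and a bounded function supported in $v\le-1$. By Lemma \ref{lem:right}, \eqref{meane} therefore holds with $\Phi$ in place of $\phi$.

To remove the mean, suppose $\phi\ge0$. Put $G(t)=t\,e[\Phi](t)\ge0$ and $b=\frac16\mu(v\Phi)$. Since $k\ge0$, \eqref{ray2} gives $G'\le C$. Hence, for $\theta>1$ and $T\le t\le\theta T$,
$$\frac{G(\theta T)}{\theta T}-C(\theta-1)\le\frac{G(t)}t\le\frac{G(T)}T+C(\theta-1).$$
The average of the middle term over $[T,\theta T]$ tends to $b$ as $T\to\infty$. Letting $T\to\infty$ and then $\theta\downarrow1$, we conclude that
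\begin{equation}\label{lime}
\lim_{t\to\infty}e[\Phi]=\tfrac16\mu(v\Phi).
\end{equation}

Every function in $C_c^\infty$ is the difference of two functions $\Phi$ of this kind. So (ii) holds on $C_c^\infty$, and then on $C_c$ by uniform approximation. Taking $0\le\phi\le1$ in (ii) and letting $\phi\uparrow1$ gives $\int v\,d\mu\le6E_*$.

\subsection{The wave number}

Let $0\le\phi\in C_c^\infty$. The mean of \eqref{ray2}, together with \eqref{lime} and (ii), gives
\begin{equation}\label{meank}
\Mean k[\phi]=\tfrac16\mu(v^2\phi).
\end{equation}
With $v=-x/t$ we have the pointwise relations
\begin{align*}
|3u_{xx}+vu|^2&=9|u_{xx}|^2-6v|u_x|^2+3v\rho_{xx}+v^2\rho\\
&\le6k-12ve+v^2\rho+3v\rho_{xx}+\tfrac{12}{p+1}v|u|^{p+1}.
\end{align*}
Multiply by $\phi(v)$ and integrate in $x$, integrating by parts twice in the term with $\rho_{xx}$. This yields
$$0\le\int\phi(v)\,|3u_{xx}+vu|^2\,dx\le6k[\phi]-12e[v\phi]+\rho[v^2\phi]+C(V+t^{-2}).$$
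By \eqref{meank}, (i), (ii) and Corollary \ref{cor:V}, the right side has mean
$$(1-2+1)\,\mu(v^2\phi)=0 .$$
Thus $Z_N(t)=\int_{|x|\le Nt}|3u_{xx}-\frac xtu|^2dx$ has mean zero for each integer $N\geq1$.

By Chebyshev's inequality we can choose $T_N\uparrow\infty$ such that
$$\big|\{t\in[2,T]:Z_N(t)>1/N\}\big|\le T/N\qquad\text{for all }T\ge T_N .$$
Let $\cT$ be the union of the sets $\{t\in[T_N,T_{N+1}):Z_N(t)\le1/N\}$. The sets $\{Z_N>1/N\}$ increase with $N$, so $\cT$ has density one. Every $Z_N$ tends to $0$ along $\cT$. This proves (iii).

\subsection{The Fourier spectrum}

Let $\mathsf A=-3\partial_x^2$, and let $\mathsf B$ be multiplication by $-x/t$. All limits in this subsection are taken along $\cT$. For $\psi\in C_c^\infty$ we have
$$(\mathsf A-\mathsf B)\psi(\mathsf B)u=\psi(\mathsf B)(\mathsf A-\mathsf B)u+O_{L^2}\big(t^{-1}\|u\|_{H^1}\big),$$
which tends to $0$ in $L^2$ by (iii).

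Let $\chi\in C_c^\infty$ with $0\le\chi\le1$, and let $z\notin\R$. Taking $\psi(v)=\chi(v)/(v-z)$, we get
$$\big[(\mathsf B-z)^{-1}-(\mathsf A-z)^{-1}\big]\chi(\mathsf B)u=(\mathsf A-z)^{-1}(\mathsf A-\mathsf B)\psi(\mathsf B)u\longrightarrow0 .$$
By (i),
\begin{equation}\label{tight}
\limsup\|(1-\chi)(\mathsf B)u\|_{L^2}^2\le\mu(\{\chi\ne1\}),
\end{equation}
and the right side can be made arbitrarily small. Hence
\begin{equation}\label{AB}
\|\phi(\mathsf A)u-\phi(\mathsf B)u\|_{L^2}\longrightarrow0
\end{equation}
for $\phi(v)=(v-z)^{-1}$. These functions span a dense subspace of $C_0(\R)$, so \eqref{AB} holds on $C_0(\R)$.

In particular \eqref{AB} holds for $\chi$, so \eqref{tight} remains true with $\mathsf A$ in place of $\mathsf B$. Writing $\phi=\phi\chi+\phi(1-\chi)$, we obtain \eqref{AB} for every bounded continuous $\phi$. Pairing with $u$ and using (i) gives the second limit in (iv). The proof of Theorem \ref{thm:main} is complete. \qed

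\section{The regions II--III}\label{sec:univ}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $\Psi=0$ on $(-\infty,0]$ and $\Psi=1$ on $[1,\infty)$, with $\Psi'(y)=c\,y^6(1-y)^6$ in between. Since $\frac2{p+1}\le\frac23$,
$$3\Psi'+|\Psi'''|\le C(\Psi')^{2/(p+1)} .$$
For $0\le s\le t$ we use the weight
$$\omega(x,s)=\Psi\Big(\frac xL-1+\frac{3s}t\Big).$$
It vanishes for $x\le L$ when $s=0$, and it equals $1$ for $x\ge-L$ when $s=t$.

Put $Y=(\Psi')^{2/(p+1)}\rho$. Since $L^{-3}\le t^{-1}$ and $j\ge\rho^{(p+1)/2}$,
$$(\omega_s+\omega_{xxx})\rho-\omega_xj\le\frac CtY-\frac1LY^{\frac{p+1}2}\le\frac{C_p}t\Big(\frac Lt\Big)^{\frac2{p-1}} .$$
The left side vanishes outside an interval of length $L$. Integrating \eqref{weighted} over $0\le s\le t$ finishes the proof.
\end{proof}

\section{The modified KdV equation}\label{sec:HM}

\subsection{Inverse scattering formulas}

We use two known results. The first is the Marchenko representation of solutions \cite{AKNS,ASbook}. Let $w_0$ be a real Schwartz function, and let $r$ be the right reflection coefficient of the system
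$$\psi_x=\begin{pmatrix}-iz&w_0\\ w_0&iz\end{pmatrix}\psi .$$
Then $r$ is a Schwartz function, and
\begin{equation}\label{rbound}
\|r\|_{L^\infty}\le\tanh\|w_0\|_{L^1},\qquad r(0)=\pm\tanh\int w_0\,dx .
\end{equation}
The function
$$F(s,t)=\frac1{2\pi}\int r(z)\,e^{izs+8iz^3t}\,dz$$
is real. If $w_0$ vanishes for $x>0$, then $F(s,0)=0$ for $s>0$. Let $H$ be the self-adjoint operator on $L^2(0,\infty)$ with kernel $F(2x+y+y',t)$. Then $\|H\|<1$, and the diagonal component of the Marchenko equation gives
\begin{equation}\label{GLM}
\int_x^\infty w(y,t)^2\,dy=2\,\mathcal R(H).
\end{equation}
Here $\mathcal R(H)$ denotes the value at $(0,0)$ of the continuous kernel of $H^2(1-H^2)^{-1}$. Equivalently, $\mathcal R(H)=\big(g,(1-H^2)^{-1}g\big)_{L^2}$ with $g=F(2x+\cdot\,,t)$.

The second result is due to Tracy--Widom \cite{TW}. Let $\mathcal A_\zeta$ be the operator on $L^2(0,\infty)$ with kernel $\Ai(\zeta+y+y')$. Its square is the Airy kernel. Then $\|\mathcal A_\zeta\|<1$ and
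\begin{equation}\label{TWf}
\mathcal R(\alpha\mathcal A_\zeta)=\int_\zeta^\infty q_\alpha(s)^2\,ds,\qquad0\le\alpha\le1 .
\end{equation}

\subsection{The comparison}

\begin{proof}[Proof of Theorem \ref{thm:HM}]
We first take $w_0\in C_c^\infty((-\infty,0))$. The function $F$ solves $F_t+8F_{sss}=0$. The fundamental solution of this equation is
$$F_1(s)=\sigma^{-1}\Ai(s/\sigma),\qquad\sigma=2(3t)^{1/3}.$$
Since $F(\cdot,0)$ is supported in $(-\infty,0]$,
\begin{equation}\label{conv}
F(s,t)=\int_0^\infty F_1(s+\tau)\,F(-\tau,0)\,d\tau .
\end{equation}
Let $H_1$ be the operator with kernel $F_1(2x+y+y')$, and let
$$(Sg)(y)=\int_0^yF(-\tau,0)\,g(y-\tau)\,d\tau .$$
Then \eqref{conv} says that $H=H_1S$. By Plancherel's theorem and \eqref{rbound}, $\|S\|\le\|r\|_{L^\infty}\le\alpha$. Therefore
$$H^2=HH^*=H_1SS^*H_1\le\alpha^2H_1^2 .$$

A dilation by $\sigma$ turns $H_1$ into $\mathcal A_\zeta$ with $\zeta=x/(3t)^{1/3}$, so $\|H_1\|<1$. The function $\lambda\mapsto\lambda/(1-\lambda)$ is operator monotone on $[0,1)$. Moreover, a continuous kernel of a nonnegative operator is nonnegative on the diagonal. It follows that
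$$\mathcal R(H)\le\mathcal R(\alpha H_1)=\sigma^{-1}\mathcal R(\alpha\mathcal A_\zeta).$$
With \eqref{GLM} and \eqref{TWf}, this is \eqref{HMbound}.

A general $w_0$ is the $L^2$ limit of functions in $C_c^\infty((-\infty,0))$ whose $L^1$ norms do not exceed that of $w_0$. The flow is continuous on $L^2$ by \cite{HGKV}, so \eqref{HMbound} passes to the limit.

It remains to prove sharpness. Let $\alpha<1$, and choose $0\le\varphi\in C_c^\infty((-\infty,0))$ with $\tanh\int\varphi=\alpha$. Let $r$ and $F$ now be associated with $\varphi$. The datum $\varepsilon^{-1}\varphi(\cdot/\varepsilon)$ has the same $L^1$ norm, and its reflection coefficient is $r(\varepsilon z)$. By \eqref{conv}, its Marchenko function is
$$F_\varepsilon(s,t)=\int_0^\infty F_1(s+\varepsilon\tau)\,F(-\tau,0)\,d\tau .$$
As $\varepsilon\to0$, this converges to $r(0)F_1=\pm\alpha F_1$ in $L^2\big((2x,\infty),(1+|s|)\,ds\big)$. The corresponding operators therefore converge to $\pm\alpha H_1$ in Hilbert--Schmidt norm, and $\mathcal R$ converges to $\mathcal R(\alpha H_1)$. Equality in \eqref{HMbound} is thus attained in the limit. For $\alpha=1$ we let $\alpha\uparrow1$, which is legitimate because $\|H_1\|<1$.
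\end{proof}

\end{document}
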